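# Parabolic Mirković–Vilonen intersections and convolution fibres are equidimensional for simply laced groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haines parametrized by alcove walks those irreducible components of a parabolic Mirković–Vilonen intersection that have the largest possible dimension. We prove that for every simply laced group there are no other components, and that this property characterizes simply laced groups. The same holds for the fibres of uncompactified convolution morphisms. Consequently, in simply laced types a spherical Hecke structure constant is nonzero exactly when the corresponding tensor multiplicity is nonzero. The saturation factors for $E_6,E_7,E_8$ improve from $36,144,3600$ to $6,12,60$.

## 1. Introduction

Let $G\supset B\supset T$ be a split connected reductive group over a field $k$, with dual group $\widehat G$. Let $\rho$ be the half-sum of the positive roots, and write $\mu^*=-w_0\mu$. Put $F=k((t))$, $\mathcal O=k[[t]]$ and $K=G(\mathcal O)$. Let $o$ be the base point of the affine Grassmannian $\mathrm{Gr}$, and let $\mathrm{inv}(x,x')$ denote the relative position of two points, a dominant coweight. All varieties are reduced.

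Let $P=MN$ be a standard parabolic subgroup, $\mu$ a dominant coweight and $\lambda$ an $M$-dominant coweight. The *parabolic Mirković–Vilonen intersection* is
$$Y_P(\mu,\lambda)=M(\mathcal O)N(F)\,t^\lambda o\ \cap\ Kt^\mu o .$$
For dominant $\mu_1,\dots,\mu_r,\nu$, the uncompactified *convolution fibre* is
$$X(\mu_\bullet;\nu)=\{(x_0,\dots,x_r): x_0=o,\ x_r=t^\nu o,\ \mathrm{inv}(x_{i-1},x_i)=\mu_i\}.$$
With $|\mu_\bullet|=\sum\mu_i$, one has
$$\dim Y_P(\mu,\lambda)\le\langle\rho,\mu+\lambda\rangle,\qquad \dim X(\mu_\bullet;\nu)\le\langle\rho,|\mu_\bullet|-\nu\rangle. \tag{1.1}$$
The numbers of components attaining these bounds are the multiplicities $[V^{\widehat G}_\mu:V^{\widehat M}_\lambda]$ and $[V^{\widehat G}_{\mu_1}\otimes\dots\otimes V^{\widehat G}_{\mu_r}:V^{\widehat G}_\nu]$ respectively; see [H1, Prop. 3.2], [MV], [H4].

### Previous results

Haines [H1, Thms. A, B] paves $Y_P(\mu,\lambda)$ by cells $\mathbb A^a\times\mathbb G_m^b$, indexed by a set $\mathcal P_\mu(\lambda)$ of positively folded alcove walks. The subset $\mathcal M_\mu(\lambda)$ of walks of dimension $\langle\rho,\mu+\lambda\rangle$ indexes the components of that dimension. Wang [W] has since identified $\mathcal M_\mu(\lambda)$ with a set of LS galleries. These results leave open whether there are components of smaller dimension.

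Smaller components were known not to occur in the following cases:

- for $P=B$, by [MV] and [NP];
- when $\mu$, respectively each $\mu_i$, is a sum of minuscule coweights, by [H2, Thm. 1.3] and [HKM, §12].

The second case covers type $A$, but not all coweights in types $D$ and $E$, and no nonzero coweight in type $E_8$. Smaller components do occur for some non-simply laced groups; see [KLM] and the example of Adams in [H1, §5].

The question is related to saturation. Let $k_\Phi$ be the least common multiple of the coefficients of the highest root. Kapovich and Millson [KM] proved saturation of tensor multiplicities with factor $k_\Phi^2$. To my knowledge this is still the best factor for $E_6,E_7,E_8$. Factor $1$ is known in type $A$ [KT] and type $D_4$ [KKM], and a recent preprint [O] proves it in type $D_n$. Together with [KM], saturation in type $D$ gives *one* component of maximal dimension in each nonempty $X(\lambda,\mu;\nu)$, but it does not exclude smaller ones.

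### New results

**Theorem 1.** *The following are equivalent.*

1. *$G$ is simply laced.*
2. *Every irreducible component of every $X(\mu_\bullet;\nu)$ has dimension $\langle\rho,|\mu_\bullet|-\nu\rangle$.*
3. *Every irreducible component of every $Y_P(\mu,\lambda)$ has dimension $\langle\rho,\mu+\lambda\rangle$.*

Combined with [H1, Thms. A, B], this gives the following strengthening of Haines's theorem.

**Corollary 2.** *Let $G$ be simply laced, and let $P,\mu,\lambda$ be arbitrary. Haines's map is a bijection from $\mathcal M_\mu(\lambda)$ onto the set of* all *irreducible components of $Y_P(\mu,\lambda)$. Every cell of the paving lies in the closure of a cell indexed by $\mathcal M_\mu(\lambda)$. Moreover,*
$$\mathcal P_\mu(\lambda)\ne\emptyset\iff Y_P(\mu,\lambda)\neq\emptyset\iff[V^{\widehat G}_\mu:V^{\widehat M}_\lambda]\ne0 .$$

**Corollary 3.** *Let $G$ be simple and simply laced.*

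1. *For every $q$, the spherical Hecke structure constant $\#X(\mu_\bullet;\nu)(\mathbb F_q)$ is nonzero if and only if $V^{\widehat G}_\nu$ occurs in $V^{\widehat G}_{\mu_1}\otimes\dots\otimes V^{\widehat G}_{\mu_r}$.*
2. *Let $\lambda+\mu-\nu$ lie in the coroot lattice. If $V^{\widehat G}_{n\nu}$ occurs in $V^{\widehat G}_{n\lambda}\otimes V^{\widehat G}_{n\mu}$ for some $n\geq1$, then it does so for $n=k_\Phi$.*
3. *Let $\mu-\lambda$ lie in the coroot lattice. If $V^{\widehat M}_{n\lambda}$ occurs in $V^{\widehat G}_{n\mu}$ for some $n\ge1$, then it does so for $n=k_\Phi$.*

*For $E_6,E_7,E_8$ one has $k_\Phi=6,12,60$.*

We do not prove the full saturation conjecture in type $E$, and we do not classify the smaller components for non-simply laced groups.

### Method

As in [H2], we reduce to triangles with one side in a generating set of the dominant coweights. As in the theory of Hecke paths [KM], we view the points of that side from the opposite vertex. The new step is to show that, at a generic point of any component, the tangent space is coisotropic for a natural alternating form. This follows once certain subspaces of Moy–Prasad quotients are shown to split (§4). We prove that they split by constructing deformations of the triangle (§§3, 5, 6).

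## 2. Reductions

Sections 3–6 prove the following statement.

**Proposition 4.** *Let $k=\mathbb C$, and let $G$ be simple, adjoint and simply laced. Let $\mu$ be a fundamental coweight, and let $\lambda,\nu$ be dominant. Then every irreducible component of $X(\lambda,\mu;\nu)$ has dimension at least $\langle\rho,\lambda+\mu-\nu\rangle$.*

**Proof of Theorem 1.** *(1)⇒(2).* First let $k=\mathbb C$. Passing to the adjoint group does not change a nonempty fibre, and fibres are compatible with products of groups. So assume that $G$ is simple and adjoint.

Suppose that all $\mu_i$ are fundamental, and use induction on $r$. The case $r\le1$ is trivial. Partition $X(\mu_\bullet;\nu)$ according to $\lambda=\mathrm{inv}(o,x_{r-1})$. By $K$-equivariance, each part is a locally trivial fibration over $X(\lambda,\mu_r;\nu)$ with fibre $X(\mu_1,\dots,\mu_{r-1};\lambda)$. By Proposition 4, (1.1) and induction, each nonempty part has pure dimension $\langle\rho,|\mu_\bullet|-\nu\rangle$. Hence so does their finite union.

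In general, write each $\mu_i$ as a sum of fundamental coweights, and form the fibre for the refined sequence. The condition that the endpoints of the $i$th block have the largest possible relative position $\mu_i$ is open. A convolution morphism is an isomorphism over the open orbit of its target. So $X(\mu_\bullet;\nu)$ is an open subvariety of the refined fibre, and has the required pure dimension.

Now let $k$ be arbitrary. The fibre comes by base change from a scheme $\mathcal X$ over $\mathbb Z$, which is open in the fibre of the compactified convolution morphism. By [H3, Thm. 1.4], the latter fibre is paved by schemes $\mathbb A^a_{\mathbb Z}\times\mathbb G_{m,\mathbb Z}^b$. Thus $\mathcal X_{\mathbb Q}$ is dense in $\mathcal X$, and each reduced irreducible component of $\mathcal X$ is flat over $\mathbb Z$. The nonempty fibres of an integral flat $\mathbb Z$-scheme of finite type all have the same pure dimension. The result over $\mathbb C$ therefore implies the result over $k$.

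*(2)⇒(3).* Let $\nu$ be orthogonal to the roots of $M$ and sufficiently large on the roots of $N$. Then
$$Y_P(\mu,\lambda)\cong X(\nu+\lambda,\mu^*;\nu)$$
by [HKM, Thm. 3.2] and [H3, Prop. 10.1].

*(3)⇒(1).* Suppose that $G$ has a non-simply laced simple factor, with highest root $\theta$. Let the simple roots of $M$ be the long simple roots of that factor. The root subgroup $u_\theta$ lies in $N$, so $Y_P(\theta^\vee,0)$ contains $u_\theta(t^{-1})o$ and is nonempty.

The nonzero weights of $V^{\widehat G}_{\theta^\vee}$ are the short coroots of the factor. An $\widehat M$-invariant vector has weight zero and is killed by the raising operators of the short simple coroots. It is killed by the other raising operators for weight reasons, so it is zero. Hence $Y_P(\theta^\vee,0)$ has no component of dimension $\langle\rho,\theta^\vee\rangle$. ∎

**Proof of Corollary 3.** Over $\mathbb F_q$, the varieties $X$ and $Y_P$ are paved by cells $\mathbb A^a\times\mathbb G_m^b$ ([H3, Thm. 1.1], [H1, Thm. A]). So they have an $\mathbb F_q$-point exactly when they are nonempty. By Theorem 1, this happens exactly when the corresponding multiplicity is nonzero. This proves (1).

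The saturation theorem for Hecke rings [KLM] states that, for $\lambda+\mu-\nu$ in the coroot lattice, if $X(n\lambda,n\mu;n\nu)(\mathbb F_q)\neq\emptyset$ for some $n\geq 1$, then the same holds for $n=k_\Phi$. The analogous statement for $Y_P(n\mu,n\lambda)$ is [HKM, Cor. 3.4(ii)]. These give (2) and (3). ∎

## 3. A generic triangle

From now on we work in the setting of Proposition 4.

### 3.1 Lattices

Let $\mathfrak g=\operatorname{Lie}G$, with Killing form $\kappa$. Give $\mathcal L=\mathfrak g((t))$ the invariant form $(v,w)=\operatorname{Res}\kappa(v,w)\,dt$.

For a point $y$ of the Bruhat–Tits building, let $K_y$ be the parahoric subgroup and $K_y^+$ its pro-unipotent radical. Let $\mathcal L_{y,r}\supset\mathcal L_{y,r+}$ be the Moy–Prasad lattices [MP]. If $y$ lies in the apartment $X_*(S)_{\mathbb R}$ of a maximal torus $S\subset G$, these are the products of the weight spaces $t^i\mathfrak g_\alpha$ whose *depth* $i+\alpha(y)$ is $\ge r$, respectively $>r$. Here $\alpha$ is a root or zero. We have
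$$\operatorname{Lie}K_y=\mathcal L_{y,0},\qquad \mathcal L_{y,r}^\perp=\mathcal L_{y,(-1-r)+}.$$
We identify $\mathrm{Gr}$ with the set of special vertices.

Put $x_0=o$ and $x_2=t^\nu o$, and regard $X=X(\lambda,\mu;\nu)$ as a subvariety of $\mathrm{Gr}$. It is the intersection of a $K_{x_0}$-orbit and a $K_{x_2}$-orbit. Fix an irreducible component $Z$ of $X$. Let $m=\theta(\mu)\le6$, where $\theta$ is the highest root.

For $s\in[0,1]$, let $y_s(x)=(1-s)x+sx_2$ be the corresponding point of the segment $[x,x_2]$. The map $x\mapsto y_s(x)$ is an equivariant morphism from the $K_{x_2}$-orbit containing $X$ to a partial affine flag variety. Its image meets finitely many $K_{x_0}$-orbits, and these are locally closed. We can therefore choose $x_1\in Z$ such that:

- $x_1$ is a smooth point of $Z$ and lies on no other component of $X$;
- for every rational $s$ with denominator at most $m$, the map $y_s$ sends a neighbourhood of $x_1$ in $Z$ into a single $K_{x_0}$-orbit.

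Write $y_s=y_s(x_1)$, $K_j=K_{x_j}$ and $\Lambda_j=\operatorname{Lie}K_j$. Write $\Lambda_{ij}$ and $\Lambda_{012}$ for the intersections of these lattices. Then $\Lambda_j^\perp=\Lambda_j$, and
$$d_{ij}:=\dim\Lambda_i/\Lambda_{ij}=2\langle\rho,\mathrm{inv}(x_i,x_j)\rangle.$$
Regarding $T_{x_1}Z$ as a subspace of $\mathcal L/\Lambda_1$, define
$$\mathcal E=\Lambda_0\cap(\Lambda_1+\Lambda_2),\qquad \mathcal U=\{\xi\in\Lambda_0:\ \xi\bmod\Lambda_1\in T_{x_1}Z\}.$$
Since $Z\subset K_0x_1\cap K_2x_1$, we have
$$\mathcal U\subset\mathcal E,\qquad\dim Z=\dim\mathcal U/\Lambda_{01}. \tag{3.1}$$

### 3.2 Two kinds of deformations

**Lemma 5.** *Let $y'$ lie in an apartment containing $x_1$ and $x_2$. Let $\delta$ be the codimension of $\mathcal L_{y',0}\cap(\Lambda_1+\Lambda_2)$ in $\mathcal L_{y',0}$. Then $\mathcal U\cap\mathcal L_{y',0}$ has codimension at most $\delta$ in $\Lambda_0\cap\mathcal L_{y',0}$.*

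*Proof.* Inside the smooth variety $K_{y'}x_1$, consider the orbits $O_j=(K_j\cap K_{y'})x_1$ for $j=0,2$. The lattices $\mathcal L_{y',0},\Lambda_1,\Lambda_2$ are products of weight spaces for one apartment, so $O_2$ has codimension $\delta$. Hence $O_0\cap O_2\subset X$ has dimension at least $\dim O_0-\delta$ at $x_1$. The tangent space of the reduced intersection has at least this dimension, and it lies in $T_{x_1}O_0\cap T_{x_1}Z$. Finally, $T_{x_1}O_0$ is the image of $\Lambda_0\cap\mathcal L_{y',0}$. ∎

In particular, $\Lambda_{01}+\Lambda_{02}\subset\mathcal U$.

**Lemma 6.** *For $j=1,2$ we have $\mathcal E\cap t^{-1}\Lambda_j\subset\mathcal U$.*

*Proof.* Let $\{j,j'\}=\{1,2\}$, and take $x_j$ as the origin. Then $K_j=K_{x_j}^+\rtimes G(\mathbb C)$. The $G(\mathbb C)$-orbit of a coweight is a partial flag variety, and any two parabolic subgroups share a maximal torus. So the Cartan decomposition lets us write
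$$x_0=h_0\eta_0,\qquad x_{j'}=h'\eta',$$
where $h_0,h'\in K_{x_j}^+$ and $\eta_0,\eta'$ are coweights of a single maximal torus of $G$.

The group $K^+_{x_j}$ acts trivially on $t^{-1}\Lambda_j/\Lambda_j$. Thus the image of $\mathcal E\cap t^{-1}\Lambda_j$ in this quotient lies in the span of the root vectors $t^{-1}e_\alpha$ with $\alpha(\eta_0)\ge1$ and $\alpha(\eta')\ge1$.

Fix such a root $\alpha$, and let $C$ be the closure of the curve $\tau\mapsto\exp(\tau t^{-1}e_\alpha)x_j$. A neighbourhood of $x_j$ in $C$ lies in $K_{\eta_0}x_j\cap K_{\eta'}x_j$.

*Because $G$ is simply laced*, $\alpha$ is the highest root for some positive system. So $1-\alpha$ is a simple affine root for an alcove at $x_j$, and $C$ is the orbit of $x_j$ under the corresponding minimal parahoric subgroup. In particular $C$ is stable under $K_{x_j}^+$. Applying $h_0$ and $h'$, we find that a neighbourhood of $x_j$ in $C$ lies in $K_0x_j\cap K_{j'}x_j$.

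Lift this curve germ to an arc $g(\tau)$ in $K_0$ with $g(0)=1$. Its tangent vector $\xi_\alpha\in\Lambda_0$ is congruent to $t^{-1}e_\alpha$ modulo $\Lambda_j$. If $j=1$, then $g(\tau)x_1\in X$. If $j=2$, then $g(\tau)^{-1}x_1\in X$. In both cases $\xi_\alpha\in\mathcal U$. Since also $\Lambda_{0j}\subset\mathcal U$, the lemma follows. ∎

### 3.3 The spaces $A_c$

Translate the triangle by an element of $G(F)$ so that $x_1=0$ and $x_2=\varpi$ lie in the standard apartment, with $\varpi$ dominant. Then $\varpi$ is a fundamental coweight and $\theta(\varpi)=m$. It defines a grading by *degree*,
$$\mathfrak g=\bigoplus_{|d|\le m}\mathfrak g(d).$$
Let $L\subset G$ be the Levi subgroup with Lie algebra $\mathfrak g(0)$. It fixes the segment $[x_1,x_2]$ pointwise.

The space $t^i\mathfrak g(d)$ lies in $\Lambda_1$ exactly when $i\ge0$, and in $\Lambda_2$ exactly when $i+d\ge0$. Its depth at $y_s$ is $i+sd=(1-s)i+s(i+d)$. Hence:

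> **(3.2)** If $t^i\mathfrak g(d)$ lies in neither $\Lambda_1$ nor $\Lambda_2$, its depth at $y_s$ is at most $-1$. For $0<s<1$, equality holds only for $t^{-1}\mathfrak g(0)$.

Fix $s\in(0,1)$ and put $y=y_s$. For $c\in\mathbb R$, let
$$V_c=\bigoplus_{i+sd=-c}t^i\mathfrak g(d)\ \cong\ \mathcal L_{y,-c}/\mathcal L_{y,(-c)+}.$$
We call the image in $V_c$ of an element of $\mathcal L_{y,-c}$ its *leading term*. The form pairs $V_c$ perfectly with $V_{1-c}$, matching opposite degrees. The space $V_0$ is the Lie algebra of a connected reductive group $G_y\supset L$, and $K_y=K_y^+\rtimes G_y$.

Now let $0<c<1$. Degree zero does not occur in $V_c$, so $V_c=V_c^+\oplus V_c^-$ according to the sign of the degree. The summands are the images of $\Lambda_2\cap\mathcal L_{y,-c}$ and $\Lambda_1\cap\mathcal L_{y,-c}$ respectively. Write $p=p^++p^-$ for $p\in V_c$, and define
$$A_c=\text{the image of }\Lambda_0\cap\mathcal L_{y,-c}\text{ in }V_c .$$
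A subspace of $V_c$ is **split** if it is the sum of its intersections with $V_c^+$ and $V_c^-$. An element $p\in A_c$ is **split** if $p^+,p^-\in A_c$. The annihilator of a split subspace is split.

The group $K_y$ acts transitively on the apartments containing $y$. Hence $x_0=hg(y+q_0)$ for some $h\in K_y^+$, $g\in G_y$ and $q_0\in X_*(T)_{\mathbb R}$. Put $q=\operatorname{Ad}(g)q_0$, a real cocharacter of $G_y$. Since $x_0$ is special, the weights of $q$ on $V_c$ lie in $c+\mathbb Z$, and
$$\operatorname{Ad}(h)^{-1}\Lambda_0=\prod_{c\in\mathbb R}\big(\text{sum of the $q$-weight spaces of weight}\ge c\text{ in }V_c\big). \tag{3.3}$$
The element $h$ does not change leading terms. So for $0<c<1$, the space $A_c$ is the sum of the positive weight spaces of $q$ in $V_c$, and $q$ has no zero weight there. In particular,
$$A_{1-c}=A_c^\perp. \tag{3.4}$$

**Lemma 7.** *Let $0<s<1$ and $0<c<1$.*

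1. *If $s$ is not a rational number with denominator at most $m$, then $A_c$ is split.*
2. *The leading term of every $\xi\in\mathcal U\cap\mathcal L_{y,-c}$ is a split element of $A_c$.*

*Proof.* In case (1) we have $G_y=L$. So $q$ commutes with $\varpi$, and $A_c$ is graded by degree.

For (2), we may now assume that $s$ has denominator at most $m$. By (3.2), we can write $\xi=\xi_1+\xi_2$ with $\xi_j\in\Lambda_j\cap\mathcal L_{y,-c}$. Then $\xi_2\in\operatorname{Lie}K_2$ represents a tangent vector of $Z$. By $K_2$-equivariance, the differential of $x\mapsto y_s(x)$ sends this vector to $\xi_2\bmod\mathcal L_{y,0}$. By the choice of $x_1$, the image is tangent to $K_0y$. Thus $\xi_2\in\Lambda_0+\mathcal L_{y,0}$, and the leading term of $\xi_2$ lies in $A_c$. This is the positive part of the leading term of $\xi$. ∎

## 4. Splitting implies the dimension bound

**Proposition 8.** *If $A_c$ is split for all $s,c\in(0,1)$, then $\dim Z\ge\langle\rho,\lambda+\mu-\nu\rangle$.*

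*Proof.* Write an element $\eta\in\mathcal E$ as $\eta_1+\eta_2$ with $\eta_j\in\Lambda_j$. For $\xi,\eta\in\mathcal E$, set
$$\omega(\xi,\eta)=(\xi,\eta_2)=(\xi_1,\eta_2).$$
Since the three lattices are isotropic, $\omega$ is well defined and alternating. Its radical contains $\mathcal R=\Lambda_{01}+\Lambda_{02}$. Put
$$\mathcal T=\sum_{s\in[0,1]}\Lambda_0\cap\mathcal L_{y_s,0}.$$
By (3.2) and Lemma 5, we have $\mathcal R\subset\mathcal T\subset\mathcal U$. We claim that $\mathcal T$ is coisotropic in $\mathcal E$.

Let $\eta\in\mathcal E$ be $\omega$-orthogonal to $\mathcal T$. Then for all $s\in[0,1]$,
$$\eta_2\in(\Lambda_0\cap\mathcal L_{y_s,0})^\perp=\Lambda_0+\mathcal L_{y_s,(-1)+}. \tag{4.1}$$
For $w\in(\eta_2+\Lambda_0)\cap(\Lambda_1+\Lambda_2)$, let $f_w(s)$ be the minimum of $0$ and the numbers $i+sd$ for which $w$ has a nonzero component in $t^i\mathfrak g(d)$. Components in $\Lambda_{12}$ do not affect $f_w$. So only finitely many functions $f_w$ occur, and they are continuous and piecewise linear on $[0,1]$. Let $f$ be their maximum. By (4.1) and (3.2), $f>-1$. The values $f(0)$ and $f(1)$ are integers, so they are zero.

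Suppose that $f$ has a negative minimum $-c$, attained at $s$. Then $s,c\in(0,1)$. Choose $w'$ and $w''$ such that $f=f_{w'}$ just to the left of $s$ and $f=f_{w''}$ just to the right. Both lie in $\mathcal L_{y_s,-c}$. Since $f\geq -c$, the leading term $\bar w'$ lies in $V_c^-$ and the leading term $\bar w''$ lies in $V_c^+$.

As $w''-w'\in\Lambda_0$, we have $\bar w''-\bar w'\in A_c$. Splitting gives $\bar w'\in A_c$. Subtracting from $w'$ an element of $\Lambda_0$ with the same leading term shows that $f(s)>-c$, a contradiction.

Thus $f=0$, which means that $\eta_2\in\Lambda_0+\mathcal L_{y_s,0}$ for all $s$. Choose $0=s_0<\dots<s_l=1$ such that, of any two consecutive lattices $\mathcal L_{y_{s_j},0}$, one contains the other. It suffices to take the points where the segment crosses a wall, together with one point in each intervening interval. Write
$$\eta_2=\zeta_j+v_j,\qquad\zeta_j\in\Lambda_0,\quad v_j\in\mathcal L_{y_{s_j},0},$$
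with $\zeta_0=\eta$ and $\zeta_l=0$. Each difference $\zeta_j-\zeta_{j+1}=v_{j+1}-v_j$ lies in $\mathcal T$. Summing gives $\eta\in\mathcal T$, which proves the claim.

It follows that $\dim\mathcal T/\mathcal R\ge\frac12\dim\mathcal E/\mathcal R$. With (3.1), this gives
$$2\dim Z\ge\dim\mathcal E/\Lambda_{01}+\dim\mathcal R/\Lambda_{01}.$$
The number $\iota=\dim\Lambda_j/\Lambda_{012}$ is independent of $j$, since the lattices are self-dual. The space
$$\Lambda_0/\mathcal E\cong(\Lambda_0+\Lambda_1+\Lambda_2)/(\Lambda_1+\Lambda_2)$$
is dual to $\Lambda_{12}/\Lambda_{012}$. Therefore
$$\dim\mathcal E/\Lambda_{01}=d_{01}-(\iota-d_{12}),\qquad\dim\mathcal R/\Lambda_{01}=\iota-d_{02}.$$
Their sum is $d_{01}+d_{12}-d_{02}=2\langle\rho,\lambda+\mu-\nu\rangle$. ∎

## 5. Criteria for splitting

Fix $s\in(0,1)$ and $y=y_s$. Let $z$ be a rational cocharacter of a maximal torus of $L$. Call $z$ **small** if, for every $c'\in(0,1]$, all weights of $z$ on $V_{c'}$ are at most $c'$. Let $\delta(z)$ be the number of roots $\alpha$ of $L$ with $\alpha(z)=1$.

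**Lemma 9.** *Let $z$ be small, put $\mathcal Q=\Lambda_0\cap\mathcal L_{y+z,0}$, and let $0<c<1$.*

1. *$\mathcal U\cap\mathcal Q$ has codimension at most $\delta(z)$ in $\mathcal Q$.*
2. *$\mathcal Q$ contains $\operatorname{Ad}(h)p$ for every $p\in A_c$ of $z$-weight $c$.*
3. *If $\delta(z)=0$, every $p\in A_c$ of $z$-weight $c$ is split.*

*Proof.* A vector of $z$-weight $w$ in $V_{c'}$ has depth $w-c'$ at $y+z$. Since $V_{c'+1}=t^{-1}V_{c'}$, this depth is $\le0$ for all $c'>0$, and is $<0$ for $c'>1$.

By (3.2), the only weight spaces of $\mathcal L_{y+z,0}$ outside $\Lambda_1+\Lambda_2$ are therefore the $t^{-1}\mathfrak g_\alpha$ counted by $\delta(z)$. Lemma 5 gives (1).

Passing to opposite affine roots, every affine root that is positive at $y$ is nonnegative at $y+z$. So $h\in K_y^+\subset K_{y+z}$, and (2) follows from (3.3). Part (3) follows from (1), (2) and Lemma 7. ∎

When $c$ is fixed, we write $V=V_c$ and $A=A_c$. The symbols $V(d)$, $V_{\ge d}$, $V_{<d}$ and so on refer to the degree.

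**Lemma 10.** *Let $c=\frac12$. Suppose that the degrees in $V$ lie in $[-D,D]$, where $2D>m$. If all elements of $A\cap V_{<D}$ and of $A\cap V_{>-D}$ are split, then $A$ is split.*

*Proof.* By (3.4), $A=A^\perp$. Hence $A+V(-D)=(A\cap V_{<D})^\perp$ is split. So for $p\in A$ we have $p^-\in(A\cap V^-)+V(-D)$. Similarly $p^+\in(A\cap V^+)+V(D)$. Therefore
$$A=A^\flat+(A\cap V^+)+(A\cap V^-),\qquad A^\flat=A\cap\big(V(D)\oplus V(-D)\big).$$

Let $p,p'\in A^\flat$. Since $\mathfrak g(\pm2D)=0$, the bracket $[p,p']$ lies in $t^{-1}\mathfrak g(0)$ and commutes with $\varpi$. It is ad-nilpotent, because all its $q$-weights are positive. So its Killing pairing with $\varpi$ vanishes. Using $(p,p')=0$, we get
$$0=([\varpi,p],p')=D\,(p^+-p^-,p')=2D\,(p^+,p').$$
The vector $p^+=p-p^-$ is also orthogonal to $A\cap V^+$ and to $A\cap V^-$. Thus $p^+\in A^\perp=A$. ∎

We also need a consequence of the Bruhat decomposition of $G_y$. Let $R^\pm\subset G_y$ be the unipotent subgroups of positive and negative degree. The space $A$ is stable under the parabolic subgroup defined by $q$. So there are a maximal torus $S\subset L$, a conjugate $q'\in X_*(S)_{\mathbb R}$ of $q$, and an element $u\in R^+$ such that
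$$A=u\cdot\bigoplus_{a(q')>0}\mathbb Ce_a, \tag{5.1}$$
where the $e_a$ are the $S$-weight vectors of $V$. Hence $A\cap V_{\ge d}$ is spanned by the vectors $ue_a$ with $a(q')>0$ and $\deg a\ge d$. The analogous statement holds for $R^-$ and $V_{\le d}$.

## 6. All the spaces $A_c$ are split

By Proposition 8, this statement completes the proof of Proposition 4.

By Lemma 7(1), we may assume that $s$ has denominator $n\le m$. We may assume $c\in\frac1n\mathbb Z$, since otherwise $V_c=0$. By (3.4), we may assume $c\le\frac12$.

The only properties of the subspace $\mathcal U\subset\mathcal E$ used below are Lemmas 5–7, whose statements are symmetric in $x_1$ and $x_2$. Exchanging these points replaces $s$ by $1-s$ and $\varpi$ by $\varpi^*$. So we may also assume $s\le\frac12$.

### 6.1 The case $sm+c<2$

If $i+sd\ge-c$ and $d\le m$, then $i>-2$. Together with (3.2), this gives
$$\Lambda_0\cap\mathcal L_{y,-c}\subset\mathcal E\cap t^{-1}\Lambda_1.$$
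So $A$ is split by Lemmas 6 and 7. This settles $m\le2$, and hence types $A$ and $D$.

Since $m\le6$, the remaining possibilities are as follows.

| $s$ | $c$ | $m$ |
|---|---|---|
| $1/2$ | $1/2$ | $3,4,5,6$ |
| $1/3$ | $1/3$ | $5,6$ |
| $1/4$ | $1/2$ | $6$ |
| $2/5$ | $1/5,\ 2/5$ | $5,6$ |

### 6.2 The case $m=3$

Here $s=c=\frac12$. The only summand of $\mathcal L_{y,-1/2}$ outside $t^{-1}\Lambda_1$ is $V(3)$, and the only one outside $t^{-1}\Lambda_2$ is $V(-3)$. By Lemmas 6 and 7, all elements of $A\cap V_{<3}$ and $A\cap V_{>-3}$ are split. Apply Lemma 10 with $D=3$. This completes type $E_6$.

### 6.3 The five coweights with $m\ge4$

The following table uses Bourbaki's numbering. The last four columns give the type of $G_y$ for the denominators $n$ that remain.

| $G,\varpi$ | $L$ | $\dim\mathfrak g(0),\dots,\dim\mathfrak g(m)$ | $n=2$ | $n=3$ | $n=4$ | $n=5$ |
|---|---|---|---|---|---|---|
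| $E_7,\varpi_4$ | $A_1A_2A_3$ | $27,24,18,8,3$ | $D_6A_1$ | | | |
| $E_8,\varpi_3$ | $A_1A_6$ | $52,42,35,14,7$ | $E_7A_1$ | | | |
| $E_8,\varpi_6$ | $A_2D_5$ | $54,48,30,16,3$ | $D_8$ | | | |
| $E_8,\varpi_5$ | $A_4A_3$ | $40,40,30,20,10,4$ | $D_8$ | $A_8$ | | $A_4A_4$ |
| $E_8,\varpi_4$ | $A_1A_2A_4$ | $36,30,30,20,15,6,5$ | $E_7A_1$ | $E_6A_2$ | $A_7A_1$ | $A_4A_4$ |

To check these types, note that $\operatorname{Lie}G_y\cong\bigoplus_{n\mid d}\mathfrak g(d)$ is semisimple. Its diagram is obtained by deleting one node from the extended Dynkin diagram, and its dimension determines which type occurs.

The spaces $V_{j/n}$, for $0<j<n$, are the remaining pieces of the corresponding standard $\mathbb Z/n$-grading of $\mathfrak g$ (see [Ka, Ch. 8]). Up to automorphisms of the factors, they are the following.

| $G_y$ | $V_{1/n},\dots,V_{(n-1)/n}$ |
|---|---|
| $D_6A_1$ | $\mathbf{32}\otimes\mathbb C^2$ |
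| $E_7A_1$ | $\mathbf{56}\otimes\mathbb C^2$ |
| $D_8$ | a half-spin module |
| $E_6A_2$ | $\mathbf{27}\otimes\mathbb C^3$ and its dual |
| $A_8$ | $\bigwedge^3\mathbb C^9,\ \bigwedge^6\mathbb C^9$ |
| $A_7A_1$ | $\bigwedge^2\mathbb C^8\otimes\mathbb C^2,\ \bigwedge^4\mathbb C^8,\ \bigwedge^6\mathbb C^8\otimes\mathbb C^2$ |
| $A_4A_4$ | $\bigwedge^j\mathbb C^5\otimes\bigwedge^{2j\bmod5}\mathbb C^5$ for $j=1,\dots,4$ |

The group $L$ is a maximal Levi subgroup of $G_y$, so it contains all simple factors of $G_y$ but one. From the types, it contains the factor $A_1$ or $A_2$ whenever there is one, and it contains one factor of $A_4A_4$.

### 6.4 Types $E_6A_2$ and $A_4A_4$

Let $H$ be the factor contained in $L$, and choose a maximal torus of $H$ that commutes with $q$. Then $A$ is a sum of weight spaces for this torus. Define $z$ according to the action of $H$ on $V_{1/n}$.

| $H$ acts on $V_{1/n}$ through | $z$ | largest weights on $V_{1/n},V_{2/n},\dots$ |
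|---|---|---|
| $\mathbb C^3$ | $\frac16(2,-1,-1)$ | $\frac13,\frac16$ |
| $\mathbb C^5$ | $\frac1{10}(2,2,2,-3,-3)$ | $\frac15,\frac25,\frac35,\frac3{10}$ |
| $\bigwedge^2\mathbb C^5$ | $\frac1{10}(1,1,1,1,-4)$ | $\frac15,\frac25,\frac1{10},\frac3{10}$ |

Every root of $G_y$ takes a value at most $\frac12$ on $z$. So $z$ is small and $\delta(z)=0$. For $c\le\frac12$, the largest weight of $z$ on $V_c$ is exactly $c$.

The weights of $H$ on $V_c$ form one orbit of its Weyl group. Hence each weight space has weight $c$ for some Weyl conjugate of $z$. Lemma 9(3) shows that $A$ is split.

### 6.5 Types $A_8$ and $A_7A_1$

The coweight $\varpi$ has two eigenspaces in the standard module. Call a subspace *graded* if it is $\varpi$-stable.

**Type $A_8$.** The space $A\subset\bigwedge^3\mathbb C^9$ is spanned by decomposable vectors. Each lies in $\bigwedge^3J$ for some graded six-dimensional subspace $J$, because a subspace is contained in the sum of its two projections. Let $z$ act by $\frac19$ on $J$ and by $-\frac29$ on a graded complement. Then $z$ is small, $\delta(z)=0$, and $\bigwedge^3J$ has weight $\frac13$. Apply Lemma 9(3).

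**Type $A_7A_1$.** Write $\mathbb C^8=C_3\oplus C_5$ for the eigenspaces, of dimensions $3$ and $5$. The degrees in $V=\bigwedge^4\mathbb C^8$ are $\pm2,\pm6$. The two extreme pieces are $\bigwedge^4C_5$ and $\bigwedge^3C_3\otimes C_5$. By (5.1) and its analogue, $A\cap V_{>-6}$ and $A\cap V_{<6}$ are spanned by decomposable vectors.

Consider the four-plane of such a vector.

- If the component in $\bigwedge^4C_5$ vanishes, both projections of the plane have dimension at most $3$.
- If the component in $\bigwedge^3C_3\otimes C_5$ vanishes, the projections to $C_3$ and $C_5$ have dimensions at most $2$ and $4$.

In either case the vector lies in $\bigwedge^4J$ for a graded six-dimensional subspace $J$. Let $z$ act by $\frac18$ on $J$ and by $-\frac38$ on a graded complement. Then $z$ is small, $\delta(z)=0$, and the vector has weight $\frac12$, so it is split. Lemma 10 with $D=6$ shows that $A$ is split.

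### 6.6 Types $D_6A_1$ and $E_7A_1$

Let $H\subset L$ be the factor $A_1$, and let $G'$ be the other factor. Choose a maximal torus of $H$ commuting with $q$, and a root $\alpha$ of $H$ with $\alpha(q)\ge0$. Note that $\alpha(q)\in\mathbb Z$. The cocharacter $z=\alpha^\vee/2$ is small, and $\delta(z)=1$.

Decompose $V=V'\oplus V''$ and $A=A'\oplus A''$ into $z$-weights $\frac12$ and $-\frac12$. Since $A''$ is the annihilator of $A'$ in $V''$, it suffices to show that $A'$ is split. Let $\mathcal Q$ be as in Lemma 9. Thus $\operatorname{Ad}(h)A'\subset\mathcal Q$, and $\mathcal U\cap\mathcal Q$ has codimension at most one in $\mathcal Q$.

**Suppose $\alpha(q)\ge1$.** By (3.3), and since $h\in K_{y+z}$, the vector $\operatorname{Ad}(h)(t^{-1}e_\alpha)$ lies in $\mathcal Q$. It differs from $t^{-1}e_\alpha$ by terms of depth $>-1$ at $y$. By (3.2), it is therefore not in $\Lambda_1+\Lambda_2$. Hence
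$$\mathcal U\cap\mathcal Q\subset\mathcal E\cap\mathcal Q\subsetneq\mathcal Q,$$
and the first inclusion must be an equality. As $\operatorname{Ad}(h)A'\subset\mathcal E\cap\mathcal Q$, Lemma 7 shows that $A'$ is split.

**Suppose $\alpha(q)=0$.** By Lemma 7, the split elements have codimension at most one in $A'$. We show that this codimension is even.

Both $q$ and $\varpi$ are now real cocharacters of $G'$, and $V'$ is its minuscule module of dimension $32$ or $56$. Take a maximal torus of $G'$ containing $\varpi$. Let $\Pi=-\Pi$ be the set of weights of $V'$, and let $\Pi^+$ be the subset of positive degree. Let $\Sigma_0\subset\Pi$ be the set of weights that are positive on a fixed conjugate of $q$ in this torus. It contains exactly one weight from each pair $\pm a$.

By the Bruhat decomposition, there are Weyl translates $\Sigma,\Sigma'$ of $\Sigma_0$ with
$$\dim A'\cap V^+=|\Sigma\cap\Pi^+|,\qquad\dim A'\cap V^-=|\Sigma'\setminus\Pi^+|.$$
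The codimension in question is therefore $|\Sigma'\cap\Pi^+|-|\Sigma\cap\Pi^+|$.

It remains to see that a reflection $s_\beta$ does not change the parity of $|\Sigma\cap\Pi^+|$. The change is congruent to $|\Sigma\setminus s_\beta\Sigma|$ modulo $2$. The set $\Sigma\setminus s_\beta\Sigma$ carries the involution $a\mapsto-s_\beta a$, and a fixed point would be proportional to $\beta$. But if roots have squared length $2$, then each $a\in\Pi$ has squared length $\frac32$ and satisfies $|\langle a,\beta^\vee\rangle|\le1$. So there is no fixed point. The codimension is even, hence zero.

### 6.7 Type $D_8$

Here $\mathbb C^{16}=J_+\oplus J_0\oplus J_-$, with $\varpi$ acting by $2,0,-2$. The dimension $\ell$ of $J_\pm$ is $3$ for $\varpi_6$ and $5$ for $\varpi_5$.

The weights of $V$ have the form $a=\frac12\sum_{j=1}^8\sigma_j\varepsilon_j$ with $\sigma_j=\pm1$, and $\deg a=\sigma_1+\dots+\sigma_\ell$. A *pure spinor* is a $G_y$-translate $p$ of a weight vector. Its Clifford annihilator $\operatorname{Ann}(p)\subset\mathbb C^{16}$ is a maximal isotropic subspace. For $p=e_a$, it is spanned by the vectors of weights $\sigma_j\varepsilon_j$.

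> **(6.1)** Let $p\in A$ be a pure spinor. If $\operatorname{Ann}(p)$ contains linearly independent vectors $v_1\in J_+$ and $v_2\in J_+\cup J_0$, then $p$ is split.

To see this, choose a maximal torus of $L$ for which $v_1$ and $v_2$ are weight vectors. The sum $\gamma$ of their weights is a root of positive degree. The cocharacter $z=\gamma^\vee/2$ is small, and $p$ has $z$-weight $\frac12$. The only root of $G_y$ with value $1$ on $z$ is $\gamma$, so $\delta(z)=0$. Lemma 9(3) applies.

We now use the notation of (5.1).

**Step 1: all elements of $A\cap V_{\ge-1}$ are split.** Let $p=ue_a\in A$ with $\deg a\ge-1$. Since $u$ fixes $J_+$ pointwise, $\operatorname{Ann}(p)\cap J_+$ has dimension at least $(\ell-1)/2$. If $\ell=5$, then (6.1) applies. If $\ell=3$, then $\dim J_0=10$, so the eight-dimensional space $\operatorname{Ann}(p)$ also meets $J_0$ nontrivially. Again (6.1) applies.

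**Step 2: if $\ell=5$, all elements of $A\cap V_{\ge-3}$ are split.** It remains to treat $p=ue_a\in A$ with $\deg a=-3$. Number the coordinates so that $\sigma_1=1$ and $\sigma_2=\dots=\sigma_5=-1$. Write $u=\exp(\phi+\psi)$, with $\phi$ of degree $2$ and $\psi$ of degree $4$. Let $\mathbf x(u)$ be the $4\times3$ matrix of the coefficients of $\phi$ at the roots
$$\beta_{ij}=\varepsilon_i-\sigma_j\varepsilon_j,\qquad2\le i\le5,\quad6\le j\le8 .$$

Let $v_1\in J_+$ have weight $\varepsilon_1$. For $v$ in the three-dimensional space $J_0\cap\operatorname{Ann}(e_a)$, we have $uv=v+\phi v$. The map $v\mapsto\phi v\in J_+/\mathbb Cv_1$ has matrix $\mathbf x(u)$. If this matrix has rank at most $2$, then $\operatorname{Ann}(p)$ contains both $v_1$ and a nonzero vector $v$ of the kernel. So $p$ is split by (6.1). This argument applies to every $u'\in R^+$ with $u'e_a\in A$ and $\operatorname{rank}\mathbf x(u')\le2$.

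Now suppose that $\mathbf x(u)$ has rank $3$. The torus $S$ and the roots of $L$ orthogonal to $a$ generate a subgroup of type $A_3A_2$. It stabilizes $\mathbb Ce_a$ and acts on the matrices by row and column operations. Choose a Borel subgroup of it that contains $S$ and whose roots are nonnegative on $q'$. This Borel subgroup preserves $u^{-1}A$. After conjugating $S$ and $q'$ by one of its elements, we may therefore assume that $\mathbf x(u)$ has exactly three nonzero entries, in distinct rows and columns. Let $b_1,b_2$ be two of these entries, at the roots $\beta_1,\beta_2$.

Suppose first that $(a+\beta_i)(q')>0$ for $i=1$ or $i=2$. Then $ue_{a+\beta_i}$ lies in $A\cap V_{\ge-1}$, so it is split by Step 1. Put $u'=u\exp(-b_ie_{\beta_i})$. The vector $u'e_a$ differs from $p$ by a multiple of $ue_{a+\beta_i}$, so it lies in $A$. The matrix $\mathbf x(u')$ has rank $2$, so $u'e_a$ is split. Hence $p$ is split.

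Otherwise $a+\beta_1$ and $a+\beta_2$ are both negative on $q'$, while $a$ is positive on $q'$. Then
$$a'=-(a+\beta_1+\beta_2)=a-(a+\beta_1)-(a+\beta_2)$$
is a weight of $V$ of degree $-1$ with $a'(q')>0$. By Step 1, $ue_{a'}$ is split, so its negative part $e_{a'}$ lies in $A$. Since $A$ is isotropic, $(e_{a'},p)=0$. That is, $p$ has no component of weight $a+\beta_1+\beta_2$.

This component is that of $(\frac12\phi^2+\psi)e_a$. The term $\psi$ does not contribute, since $\beta_1+\beta_2$ is not a root. The only ways to write $\beta_1+\beta_2$ as a sum of two roots of degree $2$ are given by the two diagonals of the corresponding $2\times2$ submatrix, and the entries on the other diagonal are zero. So the component is a nonzero multiple of $b_1b_2$. This is a contradiction, and Step 2 follows.

**Conclusion.** Steps 1 and 2 show that all elements of $A\cap V_{>-\ell}$ are split. Exchanging $J_+$ with $J_-$ and $R^+$ with $R^-$ gives the same for $A\cap V_{<\ell}$. Since $2\ell>m$, Lemma 10 shows that $A$ is split.

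All cases have been treated. This proves Proposition 4, and with it Theorem 1 and its corollaries. ∎

## References

- [H1] T. Haines, *Alcove walk models for parabolic Mirković–Vilonen intersections and branching to Levi subgroups*, arXiv:2405.17174.
- [H2] T. Haines, *Equidimensionality of convolution morphisms and applications to saturation problems*, Adv. Math. 207 (2006); arXiv:math/0501504.
- [H3] T. Haines, *Cellular pavings of fibers of convolution morphisms*, Épijournal Géom. Algébrique 9 (2025), Art. 9.
- [H4] T. Haines, *Structure constants for Hecke and representation rings*, Int. Math. Res. Not. 2003, no. 39, 2103–2119.
- [HKM] T. Haines, M. Kapovich, J. Millson, *Ideal triangles in Euclidean buildings and branching to Levi subgroups*, J. Algebra 361 (2012), 41–78.
- [Ka] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.
- [KKM] M. Kapovich, S. Kumar, J. Millson, *The eigencone and saturation for Spin(8)*, Pure Appl. Math. Q. 5 (2009).
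- [KLM] M. Kapovich, B. Leeb, J. Millson, *The generalized triangle inequalities in symmetric spaces and buildings with applications to algebra*, Mem. Amer. Math. Soc. 192 (2008).
- [KM] M. Kapovich, J. Millson, *A path model for geodesics in Euclidean buildings and its applications to representation theory*, Groups Geom. Dyn. 2 (2008); arXiv:math/0411182.
- [KT] A. Knutson, T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I*, J. Amer. Math. Soc. 12 (1999), 1055–1090.
- [MP] A. Moy, G. Prasad, *Unrefined minimal $K$-types for $p$-adic groups*, Invent. Math. 116 (1994), 393–408.
- [MV] I. Mirković, K. Vilonen, *Geometric Langlands duality and representations of algebraic groups over commutative rings*, Ann. of Math. 166 (2007), 95–143.
- [NP] B. C. Ngô, P. Polo, *Résolutions de Demazure affines et formule de Casselman–Shalika géométrique*, J. Algebraic Geom. 10 (2001), 515–547.
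- [O] OpenAI, *Tensor saturation for even spin groups*, preprint, September 2026, github.com/openai/math.
- [W] W. Wang, *Alcove walks, crystal structure and a Levi branching rule*, arXiv:2610.41929.
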